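\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,enumitem,hyperref}
\usepackage[centering]{geometry}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathscr{Q}}
\newcommand{\sub}{\mathbf{Sub}}
\newcommand{\QZ}{\mathrm{QZ}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hol}{Hol}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{question}[defin]{Question}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}

\title{Lattices of small covolume in products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite product of non-discrete, compactly generated, quasi just-non-compact totally disconnected locally compact groups. Caprace and Le Boudec proved that the lattices of $G$ with dense projections and at most $r$ orbits on a Cayley--Abels graph are uniformly discrete, and asked whether the dependence on $r$ can be removed.

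We show that the dependence is at most linear: no non-trivial element of such a lattice fixes a vertex in one factor and a ball of radius $Cr$ in each of the others. This rate is optimal, and the answer to their question is negative. Indeed, in a product of two simple Burger--Mozes groups, the covolumes of cocompact lattices with dense projections can form a dense subset of $(0,\infty)$. This also answers a question of Burger--Mozes and disproves a conjecture of Glasner. Finally, we prove Wang's finiteness theorem for non-uniform lattices in $G$ under a hypothesis weaker than property (T).
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Uniform discreteness}

In a connected semisimple Lie group without compact factors, each lattice has finitely many discrete overgroups (H.~C.~Wang \cite{Wang}), and covolumes of lattices do not accumulate at $0$ (Kazhdan--Margulis \cite{KM}). Both statements fail in the automorphism group of a regular tree, by Bass--Kulkarni \cite{BK}. The work of Glasner \cite{Gl}, Burger--Mozes \cite{BM3} and Caprace--Le Boudec \cite{CLB} shows that part of this rigidity returns for irreducible lattices in products. This paper is about how much of it does.

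Our setting is that of \cite{CLB}. We write \textbf{tdlc} for totally disconnected locally compact. A non-compact group is \textbf{quasi just-non-compact} if its non-discrete closed normal subgroups are all cocompact. Let $\QQ$ be the class of quasi just-non-compact tdlc groups that are compactly generated and non-discrete. It contains all compactly generated non-discrete tdlc groups that are topologically simple. A subgroup of $G=G_1\times\dots\times G_n$ has \textbf{dense projections} if its image under each projection $p_i\colon G\to G_i$ is dense.

Suppose that $G_i\in\QQ$ for all $i$. By \cite[Theorem~B]{CLB}, for each compact set $K\subset G$ some identity neighbourhood $V_K$ meets trivially every lattice $\Gamma$ with dense projections such that $G=\Gamma K$. The neighbourhood comes from a compactness argument, which does not say how fast $V_K$ shrinks as $K$ grows.

We measure the size of $V_K$ on graphs. A \textbf{graph model} of $L\in\QQ$ is a connected locally finite graph $X$ such that $L$ is a closed subgroup of $\Aut(X)$ with finitely many orbits on the vertex set $VX$, and every discrete normal subgroup of $L$ acts freely on $VX$. A Cayley--Abels graph associated with a small enough compact open subgroup is a graph model (see \S\ref{ss:qjnc}). Fixing a ball always means fixing it pointwise.

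\begin{thmintro}\label{thm:linear}
Let $G_1,\dots,G_n\in\QQ$ have graph models $X_1,\dots,X_n$. There is a constant $C$ with the following property. Let $\Gamma\le G_1\times\dots\times G_n$ be a discrete subgroup with dense projections and at most $r$ orbits on $\prod VX_i$. If $\gamma\in\Gamma$ fixes a vertex in one of the graphs $X_i$ and a ball of radius $Cr$ in each of the others, then $\gamma=1$.
\end{thmintro}

For Cayley--Abels graphs with $\prod VX_i=G/U$, one may therefore take for $V_K$ the fixator of a ball of radius $C\,|KU/U|$. It also follows that a lattice as in the theorem has covolume at least $\exp(-\exp(C'r))$, with $C'$ independent of $r$.

\subsection{Lattices in products of two trees}

Three open problems suggested that the dependence on $r$ might be unnecessary.
\begin{enumerate}[label=\arabic*)]
\item Caprace--Le Boudec \cite[Question~5.1]{CLB} asked whether a single identity neighbourhood of $G$ meets trivially all cocompact lattices with dense projections. They left this open even for topologically simple factors.
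\item Burger--Mozes \cite[Question~1.2]{BM3} asked whether these lattices have covolume bounded away from $0$ when $G$ is a product of two non-discrete, closed, locally quasi-primitive groups of tree automorphisms.
\item Glasner \cite[Conjecture~1.5]{Gl} conjectured a positive lower bound for the covolume of irreducible lattices in $\Aut(T_1)\times\Aut(T_2)$ with primitive local actions, where $T_1,T_2$ are regular trees. Here irreducible means that the projections are non-discrete.
\end{enumerate}
The conjecture holds for vertex-transitive lattices with $2$-transitive local actions \cite[Theorem~E]{CLB}. In the other direction, Caprace--Vast \cite{CV} recently built ascending chains of irreducible lattices in products of trees out of affine arithmetic groups. Their examples show that Glasner's hypothesis on local actions cannot be dropped. They do not settle the three problems, and ascending chains cannot exist in the setting of the first two, by \cite[Theorem~A]{CLB}.

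We solve all three problems in the negative. Let $U(\Alt(d))^+$ be the type-preserving subgroup of the Burger--Mozes universal group of the $d$-regular tree with local action $\Alt(d)$. For $d\ge4$ it is a simple group in $\QQ$ \cite[Proposition~3.2.1]{BM1}, and the tree is a graph model.

\begin{thmintro}\label{thm:examples}
For $i=1,2$, let $T_i$ be a regular tree of degree $d_i\ge11$ and let $G_i=U(\Alt(d_i))^+$. Given integers $R_1,R_2\ge6$ and $1\le k\le\min(R_1,R_2)$, there is a cocompact lattice $\Gamma\le G_1\times G_2$ with dense projections such that:
\begin{enumerate}[label=(\roman*)]
\item $\Gamma$ has exactly $800R_1R_2+40(R_1+R_2)$ orbits on $VT_1\times VT_2$;
\item the stabilizer in $\Gamma$ of every vertex of $T_1\times T_2$ is elementary abelian of order $4^k$;
\item some non-trivial element of $\Gamma$ fixes a ball of radius $R_1$ in $T_1$ and a ball of radius $R_2$ in $T_2$.
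\end{enumerate}
\end{thmintro}

\begin{corintro}\label{cor:covol}
Let $G=G_1\times G_2$ be as in Theorem~\ref{thm:examples}, and let $\mathcal L$ be the set of its cocompact lattices with dense projections.
\begin{enumerate}[label=(\roman*)]
\item The covolumes of the members of $\mathcal L$ form a dense subset of $(0,\infty)$.
\item For each identity neighbourhood $V$, there is $\Gamma\in\mathcal L$ all of whose conjugates meet $V$ non-trivially.
\item The radius $Cr$ in Theorem~\ref{thm:linear} cannot be replaced by any function that is $o(r)$.
\end{enumerate}
\end{corintro}

These lattices are irreducible and locally alternating. Their covolumes in $\Aut(T_1)\times\Aut(T_2)$ and in $G$ agree up to normalization, so they contradict Glasner's conjecture.

\subsection{Overgroups of non-uniform lattices}

Unlike the Kazhdan--Margulis theorem, Wang's theorem does extend to products of groups in $\QQ$. It is proved in \cite[Theorem~A]{CLB} for a lattice $\Gamma$ with dense projections when $\Gamma$ is cocompact, or when all the factors have property (T). We replace these two assumptions by a weaker one. For an index $i$, consider the condition
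\begin{itemize}
\item[$(\mathrm F_i)$] $\Gamma$ has a finitely generated subgroup $\Lambda$ such that $\overline{p_i(\Lambda)}$ is compact and open in $G_i$.
\end{itemize}

\begin{thmintro}\label{thm:wang}
Let $G_1,\dots,G_n\in\QQ$, and let $\Gamma$ be a lattice in $G=G_1\times\dots\times G_n$ with dense projections. If $(\mathrm F_i)$ holds for all $i$ with at most one exception, then $\Gamma$ has only finitely many discrete overgroups in $G$. Moreover $(\mathrm F_i)$ holds in each of the following cases:
\begin{enumerate}[label=(\arabic*)]
\item $\Gamma$ is cocompact;
\item $\prod_{j\ne i}G_j$ has property (T);
\item some open subgroup of $G_i$ is a topologically finitely generated pro-$p$ group.
\end{enumerate}
\end{thmintro}

For $n=2$, the theorem thus covers every lattice with dense projections as soon as \emph{one} factor has property (T) or is as in (3), with no further condition on the other factor. We have not been able to remove the conditions $(\mathrm F_i)$ altogether.

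\subsection{Ingredients of the proofs}

Burger--Mozes \cite{BM3} observed that elements fixing a large ball in one tree give rise to a normal subgroup of the local action on the other tree. Theorem~\ref{thm:linear} rests on a quantitative form of this idea. A pigeonhole argument finds a radius $O(r)$ at which the fixator of a ball in the other factors looks locally like a normal subgroup of $G_i$. Either this fixator acts freely on $VX_i$, or the number of orbits of $\Gamma$ is bounded independently of $r$. In the second case the results of \cite{CLB} apply.

For Theorem~\ref{thm:examples} we start from a square-tiled pillowcase with about $N$ vertices, whose horizontal and vertical skeleta are both connected. It can carry on the order of $\sqrt N$ edge-disjoint tilings by rectangles. After replacing each edge by four parallel ones, each tiling yields automorphisms fixing all vertices. A modification at two vertices then makes the local actions alternating without destroying these automorphisms. Enlarging a square complex to obtain alternating local actions is a method of Burger--Mozes \cite{BM2}.

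Theorem~\ref{thm:wang} is deduced from the cocompact case, treated in \cite{CLB}, through a description of the closed subgroups normalized by $\Gamma$.

\subsection*{Organization}

Section~\ref{sec:prelim} collects the results that we quote. Theorem~\ref{thm:linear} is proved in Section~\ref{sec:linear}, Theorem~\ref{thm:examples} and Corollary~\ref{cor:covol} in Section~\ref{sec:examples}, and Theorem~\ref{thm:wang} in Section~\ref{sec:wang}. These three sections are independent of each other.

\section{Preliminaries}\label{sec:prelim}

The Chabauty space of closed subgroups of $G$ is denoted by $\sub(G)$. All our groups are second countable, so this space is compact and metrizable. If $G=G_1\times\dots\times G_n$ and $\Sigma\subseteq\{1,\dots,n\}$, we view $G_\Sigma=\prod_{j\in\Sigma}G_j$ as a subgroup of $G$ and write $p_\Sigma$ for the projection onto it. The ball of radius $R$ around a vertex $y$ is $B(y,R)$. Products of graphs are Cartesian products.

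\subsection{Quasi just-non-compact groups and their products}\label{ss:qjnc}

\begin{prop}[{\cite[Proposition~2.9]{CLB}}]\label{prop:qjnc}
A group $L\in\QQ$ has a largest discrete normal subgroup $\QZ(L)$. It also has a non-discrete, closed, cocompact normal subgroup $L^{(\infty)}$ that lies in every non-discrete closed normal subgroup.
\end{prop}

Compact normal subgroups of $L$ are not cocompact, hence are finite. The same then holds in finite products of groups in $\QQ$. If $U\le L$ is compact open and $U\cap\QZ(L)=\{1\}$, then $U$ has trivial normal core, so any Cayley--Abels graph on $L/U$ is a graph model.

\begin{prop}[{\cite[Corollary~2.5 and Proposition~4.1]{CLB}}]\label{prop:quoted}
Let $L$ be a compactly generated tdlc group whose compact normal subgroups are finite.
\begin{enumerate}[label=(\roman*)]
\item Cocompact lattices of $L$ have discrete normalizers.
\item Let $P$ be a tdlc group and let $M\le P\times L$ be closed and cocompact. If $M\cap L$ is discrete, then $M\cap P$ is open in $M$.
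\end{enumerate}
\end{prop}

\begin{thm}[Caprace--Le Boudec]\label{thm:CLB}
Let $G=G_1\times\dots\times G_n$ with $G_i\in\QQ$.
\begin{enumerate}[label=(\roman*)]
\item Let $\Gamma\le G$ be a cocompact lattice with dense projections. There is a partition of $\{1,\dots,n\}$ such that, for each block $\Pi$, the group $p_\Pi(\Gamma)$ is discrete and $\overline{p_\Sigma(\Gamma)}\ge\prod_{j\in\Sigma}G_j^{(\infty)}$ for all $\Sigma\subsetneq\Pi$.
\item A cocompact lattice with dense projections has finitely many discrete overgroups in $G$.
\item For a compact open subgroup $U$ and $r\ge1$, the discrete subgroups with dense projections and at most $r$ orbits on $G/U$ form a closed subset of $\sub(G)$.
\end{enumerate}
\end{thm}

In \cite{CLB}, part (i) is Corollaries~4.7 and~4.13, part (ii) is Theorem~A, and part (iii) is Theorem~5.2.

\subsection{Groups acting on graphs}

The next lemma is standard; compare \cite[Lemma~3.2]{CLB}.

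\begin{lem}\label{lem:orbits}
Let a locally compact group $L$ act continuously on a connected locally finite graph $X$, and let $H\in\sub(L)$ have at most $s$ orbits on $VX$. Then the same is true of some finitely generated subgroup of $H$, and of all closed subgroups close enough to $H$.
\end{lem}

\begin{proof}
Let $Z$ be a set of representatives of the $H$-orbits. For each of the finitely many vertices $y$ adjacent to a vertex of $Z$, the group $H$ has an element sending $y$ into $Z$. This is an open condition on $H$, and it involves finitely many elements. Since $X$ is connected, every orbit of a group satisfying it meets $Z$.
\end{proof}

The \textbf{local action} of a group at a vertex is the permutation group that the stabilizer induces on the neighbours.

\begin{thm}[Trofimov--Weiss, Burger--Mozes]\label{thm:alt}
Let $T$ be a regular tree of degree $d\ge6$, and let $L\le\Aut(T)$ be closed and vertex-transitive with local action $\Alt(d)$. If a non-trivial element of $L$ fixes a ball of radius $6$, then $L$ is conjugate to $U(\Alt(d))$.
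\end{thm}

Indeed, $L$ is non-discrete by \cite[Theorem~1.4]{TW}, and the conclusion is then given by \cite[Propositions~3.2.2 and~3.3.1]{BM1}.

\section{A linear bound in the number of orbits}\label{sec:linear}

\subsection{Subgroups that look normal on balls}

In this subsection $L\in\QQ$ has graph model $X$, and $s$ is the number of orbits of $L^{(\infty)}$ on $VX$. This number is finite because $L^{(\infty)}$ is cocompact. For $N\le L$, $y\in VX$ and $D\ge1$, let $N(y,D)$ be the permutation group induced on $B(y,D)$ by the stabilizer $N_y$.

\begin{defin}
A subgroup $N\le L$ is \textbf{$D$-normal} if $(gNg^{-1})(y,D)=N(y,D)$ for all $g\in L$ and $y\in VX$.
\end{defin}

Such a subgroup is also $D'$-normal for $1\le D'\le D$. As $X$ is connected, a subgroup $N$ acts freely on $VX$ if and only if $N(y,1)$ is trivial for all $y$.

\begin{lem}\label{lem:Dnormal}
There is $D\ge1$ such that every closed $D$-normal subgroup of $L$ acts on $VX$ freely or with at most $s$ orbits.
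\end{lem}

\begin{proof}
Otherwise, choose for each $D$ a closed $D$-normal subgroup $N^D$ that does not act freely and has more than $s$ orbits. The vertices $y$ with $N^D(y,1)\neq\{1\}$ form a non-empty $L$-invariant set. After extraction, one vertex $y_0$ belongs to all these sets, and $N^D$ converges to some $N\in\sub(L)$.

The elements of $L_y$ that induce a given permutation of $B(y,R)$ form a compact open set. Hence, for fixed $g$, $y$ and $R$, we have $(gN^Dg^{-1})(y,R)=(gNg^{-1})(y,R)$ for large $D$. It follows that $N_{y_0}\ne\{1\}$ and that $N$ is $R$-normal for every $R$. Since $N$ is closed, this gives $(gNg^{-1})_y=N_y$ for all $g$ and $y$.

The closed subgroup generated by all the $N_y$ is therefore normal in $L$. It does not act freely, so it is non-discrete and contains $L^{(\infty)}$. Thus $N$ has at most $s$ orbits. By Lemma~\ref{lem:orbits} so does $N^D$ for large $D$, a contradiction.
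\end{proof}

Fix such a $D$, and an integer $\ell\ge1$ with $|L(y,D)|\le2^\ell$ for all $y$. Note that $\ell$ does not depend on the graph $X'$ below.

\begin{prop}\label{prop:dichotomy}
Let $X'$ be a connected locally finite graph. Let $\Gamma\le L\times\Aut(X')$ be a discrete subgroup with at most $r$ orbits on $VX\times VX'$, whose projection to $L$ is dense. Then at least one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item every element of $\Gamma$ that fixes a vertex of $X$ and a ball of radius $\ell r$ in $X'$ has trivial image in $L$;
\item $\Gamma$ has at most $s\cdot|\Gamma\backslash VX'|$ orbits on $VX\times VX'$.
\end{enumerate}
\end{prop}

\begin{proof}
For $z\in VX'$ and $R\ge0$, let $N_{z,R}$ be the image in $L$ of the fixator of $B(z,R)$ in $\Gamma$. It is closed, because vertex stabilizers in $\Aut(X')$ are compact. For $(g,g')\in\Gamma$ we have
\begin{equation}\label{eq:equiv}
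gN_{z,R}\,g^{-1}=N_{g'z,R}.
\end{equation}
So the order of $N_{z,R}(y,D)$ depends only on $R$ and on the $\Gamma$-orbit of $(y,z)$. For a fixed pair $(y,z)$, these groups form a descending chain in $L(y,D)$ as $R$ increases, with at most $\ell$ strict inclusions. There are at most $r$ orbits of pairs. Hence some $R\in\{0,\dots,\ell r\}$ satisfies
\[
N_{z,R}(y,D)=N_{z,R+1}(y,D)\qquad\text{for all }y,z.
\]
If $z'$ is adjacent to $z$, then $N_{z,R+1}\le N_{z',R}$, and therefore $N_{z,R}(y,D)\le N_{z',R}(y,D)$. By symmetry and connectedness, $N_{z,R}(y,D)$ is independent of $z$.

Together with \eqref{eq:equiv}, this shows that $(gN_{z,R}\,g^{-1})(y,D)=N_{z,R}(y,D)$ for a dense set of $g\in L$. The left side is a locally constant function of $g$. So $N_{z,R}$ is $D$-normal for every $z$.

Whether $N_{z,R}$ acts freely on $VX$ is determined by the groups $N_{z,R}(y,D)$, hence does not depend on $z$. If all $N_{z,R}$ act freely, then (i) holds. Otherwise each has at most $s$ orbits by Lemma~\ref{lem:Dnormal}. Each set $VX\times\{z\}$ then meets at most $s$ orbits of $\Gamma$, and (ii) holds.
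\end{proof}

\subsection{Lattices with dense projections}

We now use the notation of Theorem~\ref{thm:linear}, and set $G=G_1\times\dots\times G_n$ and $X_i'=\prod_{j\ne i}X_j$.

\begin{lem}\label{lem:bounded}
For each $r_0$ there is $c_0$ with the following property. Let $\Gamma\le G$ be discrete, with dense projections and at most $r_0$ orbits on $\prod VX_j$. If $\gamma\in\Gamma$ fixes a vertex of $X_i$ and a ball of radius $c_0$ in $X_i'$, then $p_i(\gamma)=1$.
\end{lem}

\begin{proof}
If not, there are an index $i$, such groups $\Gamma_k$, and elements $\gamma_k\in\Gamma_k$ that fix a vertex $y_k$ of $X_i$, move a neighbour of $y_k$, and fix a ball $B(z_k,k)$ of $X_i'$. Conjugating in $G$ and extracting, we may assume that $(y_k,z_k)=(y,z)$ is constant, that $\gamma_k\to\gamma$, and that $\Gamma_k\to\Gamma$. Then $\gamma$ is a non-trivial element of $\Gamma\cap G_i$ fixing $y$. By Theorem~\ref{thm:CLB}(iii), applied with $U$ a vertex stabilizer, $\Gamma$ is discrete and has dense projections. So $\Gamma\cap G_i$ is a discrete normal subgroup of $G_i$, and must act freely on $VX_i$. This is a contradiction.
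\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
It is enough to find $C$ such that, for every $i$, an element $\gamma\in\Gamma$ fixing a vertex of $X_i$ and a ball of radius $Cr$ in each other factor satisfies $p_i(\gamma)=1$. Indeed, $\gamma$ then fixes such a ball in every factor, and the same statement applies to all the other indices.

Let $\Pi$ be the block containing $i$ in Theorem~\ref{thm:CLB}(i). The group $p_\Pi(\Gamma)$ is discrete, has dense projections, and has at most $r$ orbits on $\prod_{j\in\Pi}VX_j$. There are finitely many possibilities for $(i,\Pi)$, so we may fix $i$ and assume that $\Pi=\{1,\dots,n\}$.

Let $s_j$ be the number of orbits of $G_j^{(\infty)}$ on $VX_j$, and let $r_0=s_1\cdots s_n$. By Theorem~\ref{thm:CLB}(i), $\Gamma$ has at most $\prod_{j\ne i}s_j$ orbits on $VX_i'$. Apply Proposition~\ref{prop:dichotomy} with $L=G_i$ and $X'=X_i'$. In case (i) the radius $\ell r$ suffices. In case (ii), $\Gamma$ has at most $r_0$ orbits on $\prod VX_j$, and the radius $c_0$ of Lemma~\ref{lem:bounded} suffices. We take $C=\max(\ell,c_0)$.
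\end{proof}

\section{Lattices with large vertex stabilizers}\label{sec:examples}

\subsection{Square data}

We use a version with several vertices of the data by which Burger--Mozes \cite{BM2} and Radu \cite{Radu} describe lattices in products of two trees.

A \textbf{multigraph} on a finite set $V$ is a finite set $A$ of \textbf{darts}, with an origin map $o\colon A\to V$ and an involution $a\mapsto\bar a$. We put $t(a)=o(\bar a)$ and $A_v=o^{-1}(v)$. An edge is a set $\{a,\bar a\}$. We allow $a=\bar a$, and then call $a$ a \textbf{half-edge}.

\begin{defin}
A \textbf{square datum} consists of two multigraphs $A$ (horizontal) and $B$ (vertical) on the same set $V$, and a set $Q\subseteq A\times B\times A\times B$ of \textbf{squares}, such that:
\begin{enumerate}[label=(S\arabic*)]
\item each $(a,b,a',b')\in Q$ satisfies $o(a)=o(b)$, $o(a')=t(b)$, $o(b')=t(a)$ and $t(a')=t(b')$;
\item if $(a,b,a',b')\in Q$, then $(\bar a,b',\bar a',b)\in Q$ and $(a',\bar b,a,\bar b')\in Q$;
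\item for each $v\in V$ and $(a,b)\in A_v\times B_v$, there is exactly one square $(a,b,a',b')$.
\end{enumerate}
A \textbf{vertex-fixing automorphism} is a permutation of $A\sqcup B$ that preserves each $A_v$ and each $B_v$, commutes with the involution, and preserves $Q$.
\end{defin}

The four entries of a square are its bottom, left, top and right sides. Setting $b_*(a)=a'$ in (S3) defines the \textbf{transport} $b_*\colon A_{o(b)}\to A_{t(b)}$. By (S2) it is a bijection with inverse $\bar b_*$. Composing, we obtain a transport $\beta_*$ along each vertical path $\beta$. The transports along closed vertical paths at $v$ form a group $\Hol(A_v)\le\Sym(A_v)$. The group $\Hol(B_v)$ is defined symmetrically.

\begin{prop}\label{prop:realize}
Consider a square datum with $|A_v|=d_1$ and $|B_v|=d_2$ for all $v$. Assume that $A$ and $B$ are both connected, and that each has a half-edge at every vertex. Let $F$ be a group of vertex-fixing automorphisms, and let $T_i$ be the $d_i$-regular tree. There is a discrete subgroup $\tilde\Gamma\le\Aut(T_1)\times\Aut(T_2)$ with the following properties.
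\begin{enumerate}[label=(\roman*)]
\item The subgroup $\Gamma\le\tilde\Gamma$ preserving types in both trees has index $4$. It has $4|V|$ orbits on $VT_1\times VT_2$, and all its stabilizers there are isomorphic to $F$.
\item $p_1(\tilde\Gamma)$ is vertex-transitive. For any $v$, its local action is permutation isomorphic to the group generated by $\Hol(A_v)$ and the restriction of $F$ to $A_v$. The same holds for $p_2(\tilde\Gamma)$ and $B_v$.
\item Suppose that $f\in F$ moves a horizontal dart and a vertical dart. Suppose also that, for some vertex $v$, it fixes all horizontal paths of length $R_1$ and all vertical paths of length $R_2$ starting at $v$. Then there is $\gamma\in\Gamma$ such that $p_i(\gamma)$ is non-trivial and fixes a ball of radius $R_i$, for $i=1,2$.
\end{enumerate}
\end{prop}

\begin{proof}
We build a square complex $Y$ on the vertex set $V\times\{0,1\}^2$. For $a\in A$ and $\eta\in\{0,1\}$, it has a horizontal edge $[a,\eta]$ from $(o(a),0,\eta)$ to $(t(a),1,\eta)$. For $b\in B$ and $\varepsilon\in\{0,1\}$, it has a vertical edge $[b,\varepsilon]$ from $(o(b),\varepsilon,0)$ to $(t(b),\varepsilon,1)$. For $(a,b,a',b')\in Q$, it has a square with sides $[a,0]$, $[b,0]$, $[a',1]$, $[b',1]$. Label an edge $[c,\cdot]$ by $c$ in the stated direction and by $\bar c$ in the opposite one. The edges leaving any vertex above $v$ are then labelled bijectively by $A_v\sqcup B_v$.

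By (S2), switching the coordinate $\varepsilon$, or the coordinate $\eta$, extends to a label-preserving automorphism of $Y$. Together with the action of $F$, this gives a faithful action of $F\times(\ZZ/2)^2$ on $Y$. By (S3) the link of $(v,0,0)$ is complete bipartite, hence so are all links. The half-edges connect the four vertices above each $v$, so $Y$ is connected. Its universal cover is therefore $T_1\times T_2$, with the horizontal edges in the direction of $T_1$ (see \cite[\S1]{BM2} or \cite{Wise}). We lift the labels, and let $\pi\colon VT_1\times VT_2\to V$ be the natural map.

Let $\tilde\Gamma$ consist of all lifts of elements of $F\times(\ZZ/2)^2$. It preserves the two directions and contains $\pi_1(Y)$ with finite index, so it is a discrete subgroup of $\Aut(T_1)\times\Aut(T_2)$. It preserves the fibres of $\pi$, and its label-preserving elements act transitively on each fibre. The coordinates $\varepsilon,\eta$ give the types in $T_1,T_2$, so $\Gamma$ is the group of lifts of $F$. Since $F$ fixes every vertex of $Y$, (i) follows.

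As $B$ is connected, $\pi$ maps each set $\{x_1\}\times VT_2$ onto $V$. Hence $p_1(\tilde\Gamma)$ is vertex-transitive. For a vertex $x=(x_1,x_2)$, the labels at $x$ give a bijection $\lambda_x$ from the neighbours of $x_1$ to $A_{\pi(x)}$. If a vertical path labelled $\beta$ leads from $x$ to $x'$, then $\lambda_{x'}=\beta_*\circ\lambda_x$. If $\gamma\in\tilde\Gamma$ acts on labels by $f\in F$, then $\lambda_{\gamma x}\circ p_1(\gamma)=f\circ\lambda_x$. So when $p_1(\gamma)$ fixes $x_1$, we have
\[
\lambda_x\circ p_1(\gamma)\circ\lambda_x^{-1}=\beta_*^{-1}\circ f,
\]
where $\beta$ is the closed path at $\pi(x)$ read from $x$ to $\gamma x$. All $f\in F$ occur with trivial $\beta$, by taking $\gamma$ in the stabilizer of $x$. All closed paths $\beta$ occur with $f=1$, by transitivity on the fibres. This proves (ii).

For (iii), choose $x=(x_1,x_2)$ above $v$ and let $\gamma$ be the lift of $f$ fixing $x$. A path from $x$ is determined by its labels, so $p_i(\gamma)$ fixes $B(x_i,R_i)$. Since $A$ is connected, every horizontal dart labels an edge of $T_1\times\{x_2\}$. Thus $p_1(\gamma)\ne1$, and likewise $p_2(\gamma)\neq1$.
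\end{proof}

\subsection{A pillowcase with many disjoint walls}

\begin{defin}
A \textbf{wall} in a square datum is a union $S$ of edges with the following property: whenever a side of a square lies in $S$ and the opposite side does not, the two remaining sides both lie in $S$.
\end{defin}

A union of walls is a wall. On a square-tiled surface, the edges dual to a wall form straight segments, each of which can end only by running into the interior of a perpendicular one.

Fix $R_1,R_2,k$ as in Theorem~\ref{thm:examples}, and set
\[
q=20R_1+1,\qquad m=20R_2+1,\qquad N=mq-1=400R_1R_2+20(R_1+R_2).
\]
Then $q$ is odd, $N$ is even, $mq\equiv1\pmod N$, and
\begin{equation}\label{eq:room}
k(4m+8q)\le4mR_1+8qR_2=240R_1R_2+4R_1+8R_2<N.
\end{equation}

Consider the quotient of the standard square tiling of the plane by the kernel of the map $\ZZ^2\to\ZZ/N$, $(x,y)\mapsto x+qy$. It is a torus with vertex set $\ZZ/N$. It has horizontal edges $h_j$ joining $j$ to $j+1$, vertical edges $w_j$ joining $j$ to $j+q$, and faces $\sigma_j$ with bottom $h_j$, left side $w_j$, top $h_{j+q}$ and right side $w_{j+1}$. We regard it as a square datum, each face giving four squares, one for each corner.

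A half-turn of the plane induces an involution $\iota$ of this datum, with
\[
\iota(j)=1-j,\qquad\iota(h_j)=h_{-j},\qquad\iota(w_j)=w_{1-q-j}.
\]
As $N$ is even, $\iota$ fixes no vertex. So the $\iota$-orbits of vertices and of darts, with the images of the squares, form a square datum $\mathcal P$. It has $N/2$ vertices, each with two horizontal and two vertical darts.

\begin{lem}\label{lem:pillow}
The datum $\mathcal P$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item Both multigraphs are connected, and all groups $\Hol(A_v)$, $\Hol(B_v)$ have order $2$.
\item There are a horizontal half-edge $a_0$ and a vertical half-edge $b_0$ with $o(a_0)\ne o(b_0)$.
\item There are pairwise disjoint walls $S_1,\dots,S_k$, each containing horizontal and vertical darts, and none containing $a_0$ or $b_0$.
\item For some vertex $v$, the horizontal paths of length $R_1$ and the vertical paths of length $R_2$ starting at $v$ all avoid $S_1$.
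\end{enumerate}
\end{lem}

\begin{proof}
(i) Both $1$ and $q$ generate $\ZZ/N$, which gives connectedness. A vertical path from $j$ to $\iota(j)$ in the torus transports the rightward dart at $j$ to the rightward dart at $\iota(j)$. The latter is the image under $\iota$ of the leftward dart at $j$. So the image of this path in $\mathcal P$ is closed, and its transport exchanges the two horizontal darts. The other direction is symmetric.

(ii) The involution $\iota$ reverses the edges $h_0$ and $w_{(1-q)/2}$, so their images $a_0$ and $b_0$ are half-edges. The origins $\{0,1\}$ and $\{(1-q)/2,(1+q)/2\}$ differ because $2\le(1+q)/2<N$.

(iii) For $j\in\ZZ/N$, let $S(j)$ be the union of the edges
\[
h_{j+tq}\quad(1\le t\le m)\qquad\text{and}\qquad w_{j+t}\quad(2-q\le t\le q).
\]
We check that it is a wall of the torus. A face with exactly one horizontal side in $S(j)$ is $\sigma_j$ or $\sigma_{j+mq}=\sigma_{j+1}$. The vertical sides of these faces are $w_j,w_{j+1},w_{j+2}$, which lie in $S(j)$. A face with exactly one vertical side in $S(j)$ is $\sigma_{j+q}$ or $\sigma_{j+1-q}=\sigma_{j+(m-1)q}$. The horizontal sides of these faces are the $h_{j+tq}$ with $t\in\{1,2,m-1,m\}$, which lie in $S(j)$ too. Hence $S(j)\cup\iota S(j)$ is a wall as well, and so is its image $\bar S(j)$ in $\mathcal P$.

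In each of $S(j)$ and $\iota S(j)$, the horizontal edges are indexed by an arithmetic progression of difference $q$ and length $m$, and the vertical ones by an interval of length $2q-1$. So each of these two sets meets $S(j')$ for at most $(2m-1)+(4q-3)$ values of $j'$. Thus $\bar S(j)$ meets $\bar S(j')$ for at most $4m+8q$ values of $j'$. Moreover $\bar S(j')$ contains $a_0$ or $b_0$ for at most $m+2q$ values of $j'$. We now choose $S_\nu=\bar S(j_\nu)$ successively for $\nu=1,\dots,k$. At each step at most $k(4m+8q)$ values of $j_\nu$ are forbidden, so a choice exists by \eqref{eq:room}.

(iv) The set $S(j_1)\cup\iota S(j_1)$ has at most $2m$ horizontal and $4q$ vertical edges. Each horizontal edge rules out at most $2R_1$ starting vertices of the torus, and each vertical edge at most $2R_2$. By \eqref{eq:room} some vertex remains, and we take its image in $\mathcal P$.
\end{proof}

\subsection{From walls to automorphisms}

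Let $E=(\ZZ/2)^2$, written additively. For a square $(a,b,a',b')$ of $\mathcal P$, put $\delta_1=1$ if some $S_\nu$ contains one of $a,a'$ but not the other, and $\delta_1=0$ otherwise. Define $\delta_2$ in the same way from $b,b'$.

Suppose that $\delta_1=1$, say $a\in S_\nu$ and $a'\notin S_\nu$. Then $b,b'\in S_\nu$, so $\delta_2=0$ because the walls are disjoint. Also $a'$ lies in none of $S_1,\dots,S_k$, since any of them containing $a'$ would contain $b$. The symmetric statements hold if $\delta_2=1$. In particular $\delta_1\delta_2=0$.

Define $\mathcal D_0$ on the vertex set $V$ of $\mathcal P$ as follows. Its darts are the pairs $(c,x)$ with $c$ a dart of $\mathcal P$ and $x\in E$, where $o(c,x)=o(c)$ and $\overline{(c,x)}=(\bar c,x)$. Its squares are the quadruples $((a,x),(b,y),(a',x'),(b',y'))$ such that $(a,b,a',b')$ is a square of $\mathcal P$ and
\begin{equation}\label{eq:rule}
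x+x'=\delta_1y,\qquad y+y'=\delta_2x.
\end{equation}
Let $F=E^k$. For $f=(f_1,\dots,f_k)\in F$ and a dart $c$ of $\mathcal P$, put $f(c)=f_\nu$ if $c\in S_\nu$, and $f(c)=0$ if $c$ lies in no $S_\nu$. Let $f$ act on darts by $(c,x)\mapsto(c,x+f(c))$.

\begin{lem}\label{lem:thick}
$\mathcal D_0$ is a square datum, on which $F$ acts faithfully by vertex-fixing automorphisms.
\end{lem}

\begin{proof}
Conditions (S1) and (S3) are clear. The two reflections in (S2) do not change $\delta_1$ and $\delta_2$. As $\delta_1\delta_2=0$, the equations \eqref{eq:rule} imply $\delta_1y=\delta_1y'$ and $\delta_2x=\delta_2x'$. Their solution set is therefore invariant under exchanging $x$ with $x'$, and under exchanging $y$ with $y'$. This is (S2).

To see that $f$ preserves the squares, we need $f(a)+f(a')=\delta_1f(b)$ and the symmetric identity. If $\delta_1=0$, then $f(a)=f(a')$ and both sides vanish. If $\delta_1=1$, then one of $a,a'$ lies in the same $S_\nu$ as $b$ and the other lies in none, so both sides equal $f_\nu$. The action is faithful since each $S_\nu$ is non-empty.
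\end{proof}

\subsection{Alternating local actions}

We enlarge $\mathcal D_0$ and then modify it. Take disjoint sets $M_1,M_2$ with $|M_i|=d_i-8\ge3$. At each vertex $v$, add a horizontal half-edge $\mu_v$ for each $\mu\in M_1$ and a vertical half-edge $\kappa_v$ for each $\kappa\in M_2$. For all horizontal darts $a$ and vertical darts $b$, old or new, add the squares
\[
(a,\kappa_{o(a)},a,\kappa_{t(a)})\qquad\text{and}\qquad(\mu_{o(b)},b,\mu_{t(b)},b).
\]
The two formulas agree on a pair of new darts. The result is a square datum, and the action of $F$ extends to it by fixing the new darts.

Let $u_1=o(a_0)$ and $u_2=o(b_0)$, and put
\[
\Delta_1=(\{a_0\}\times E)\cup\{\mu_{u_1}:\mu\in M_1\},\qquad
\Delta_2=(\{b_0\}\times E)\cup\{\kappa_{u_2}:\kappa\in M_2\}.
\]
The set $\Delta_i$ consists of $d_i-4\ge7$ half-edges at $u_i$. An alternating group of degree at least $5$ is generated by three involutions \cite{MSW}. So we may choose involutions $(\tau_\kappa)_{\kappa\in M_2}$ generating $\Alt(\Delta_1)$, and involutions $(\tau_\mu)_{\mu\in M_1}$ generating $\Alt(\Delta_2)$. Make the replacements
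\begin{align*}
(a,\kappa_{u_1},a,\kappa_{u_1})&\ \rightsquigarrow\ (a,\kappa_{u_1},\tau_\kappa a,\kappa_{u_1})&&(a\in\Delta_1,\ \kappa\in M_2),\\
(\mu_{u_2},b,\mu_{u_2},b)&\ \rightsquigarrow\ (\mu_{u_2},b,\mu_{u_2},\tau_\mu b)&&(b\in\Delta_2,\ \mu\in M_1).
\end{align*}
The two lines concern different squares, because $u_1\ne u_2$. Conditions (S1) and (S3) are unaffected. Condition (S2) persists because all darts involved are half-edges and $\tau_\kappa,\tau_\mu$ are involutions. We call the resulting datum $\mathcal D$.

No $S_\nu$ contains $a_0$ or $b_0$, so $F$ fixes all darts in the squares just removed or added. Hence $F$ acts faithfully on $\mathcal D$ by vertex-fixing automorphisms. From now on $A_v$ and $B_v$ refer to $\mathcal D$.

\begin{lem}\label{lem:local}
We have $\Hol(A_{u_1})=\Alt(A_{u_1})$ and $\Hol(B_{u_2})=\Alt(B_{u_2})$. The group $F$ acts on $A_{u_1}$ and on $B_{u_2}$ by even permutations.
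\end{lem}

\begin{proof}
The two directions are treated in the same way, and we consider the horizontal one. Numbering the two horizontal darts at each vertex of $\mathcal P$ identifies every $A_v$ with $E\sqcup E\sqcup M_1$. By \eqref{eq:rule}, the transport along a vertical dart of $\mathcal D_0$ translates each copy of $E$, possibly exchanges the two copies, and fixes $M_1$ pointwise. An element of $F$ acts by translations of the two copies. A non-trivial translation of $E$ is a product of two transpositions and the exchange is a product of four, so all these permutations are even. The transport along $\kappa_v$ is trivial for $v\ne u_1$, and is $\tau_\kappa$ extended by the identity for $v=u_1$. Hence all transports are even, and
\[
\Alt(\Delta_1)\le\Hol(A_{u_1})\le\Alt(A_{u_1}).
\]

By Lemma~\ref{lem:pillow}(i), some closed vertical path $b_1\cdots b_l$ at $u_1$ in $\mathcal P$ exchanges the two horizontal darts. The transport $\theta$ along $(b_1,0)\cdots(b_l,0)$ exchanges the two copies of $E$ and fixes $M_1$. The sets $\Delta_1$ and $\theta\Delta_1$ intersect and cover $A_{u_1}$. So $\Alt(\Delta_1)$ and its conjugate $\Alt(\theta\Delta_1)$ generate $\Alt(A_{u_1})$.
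\end{proof}

\subsection{The lattices and their covolumes}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Proposition~\ref{prop:realize} applies to $\mathcal D$ and $F$, and gives groups $\Gamma\le\tilde\Gamma$. The group $\Gamma$ has $4|V|=2N$ orbits of vertices, with stabilizers isomorphic to $E^k$. This gives (i) and (ii).

Let $f=(e,0,\dots,0)\in F$ with $e\ne0$. It moves exactly the darts above $S_1$. By Lemma~\ref{lem:pillow}(iii) and (iv) and Proposition~\ref{prop:realize}(iii), there is $\gamma\in\Gamma$ such that $p_i(\gamma)$ is non-trivial and fixes a ball of radius $R_i$, for $i=1,2$. This gives (iii).

By Proposition~\ref{prop:realize}(ii) and Lemma~\ref{lem:local}, the closure of $p_i(\tilde\Gamma)$ is vertex-transitive with local action $\Alt(d_i)$. Since $R_i\ge6$, Theorem~\ref{thm:alt} applies. After a conjugation we may assume that this closure is $U(\Alt(d_i))$. Then $\overline{p_i(\Gamma)}$ is a subgroup of finite index in $G_i=U(\Alt(d_i))^+$. As $G_i$ is infinite and simple, it equals $G_i$. Finally, $\Gamma$ is discrete with finitely many orbits of vertices, so it is a cocompact lattice in $G_1\times G_2$.
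\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:covol}]
In $G_i$, each edge stabilizer has index $d_i$ in the stabilizers of both endpoints. So all vertex stabilizers in $G$ have the same Haar measure, which we take to be $1$. By Serre's covolume formula, a lattice as in Theorem~\ref{thm:examples} has covolume
\[
\sum_{x\in\Gamma\backslash(VT_1\times VT_2)}\frac1{|\Gamma_x|}=\frac{800R_1R_2+40(R_1+R_2)}{4^k}.
\]
Given $t>0$, take $R_1=R_2=\lceil2^k\sqrt{t/800}\,\rceil$. This is allowed for large $k$, and the covolume tends to $t$. This proves (i).

In (ii) we may assume that $V$ is a compact open subgroup. If a conjugate of $\Gamma$ meets $V$ trivially, then the covolume of $\Gamma$ is at least the measure of $V$. So (ii) follows from (i).

For (iii), take $R_1=6$ and $k=1$. The lattice has $r=4840R_2+240$ orbits, and a non-trivial element fixing a vertex of $T_1$ and a ball of radius $R_2$ in $T_2$.
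\end{proof}

The choice $R_1=R_2=k$ gives lattices with $r$ orbits and covolume at most $\exp(-c\sqrt r)$, containing non-trivial elements that fix balls of radius $c\sqrt r$ in both trees. Here $c>0$ is a constant and $r$ is large. So although Theorem~\ref{thm:linear} is sharp as stated, we have not determined the optimal rates in two of its consequences.

\begin{question}
In Theorem~\ref{thm:linear}, is every element fixing a ball of radius $C\sqrt r$ in \emph{all} factors trivial, for a suitable $C$? Is the covolume always at least $\exp(-C\sqrt r)$?
\end{question}

\section{Wang finiteness for non-uniform lattices}\label{sec:wang}

In this section $G=G_1\times\dots\times G_n$, each $G_i\in\QQ$ has a graph model $X_i$, and $\Gamma\le G$ is a lattice with dense projections. If a closed subgroup $N\le G$ is normalized by $\Gamma$, then $N\cap G_i$ is normal in $G_i$ by density. We will also use the following consequence of the finiteness of the invariant measure on $G/\Gamma$:
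\begin{itemize}
\item[$(*)$] for each $\epsilon>0$ there is a compact set $\Omega\subset G$ whose image in $G/\Gamma$ meets every Borel set of measure at least $\epsilon$.
\end{itemize}

\subsection{Closed subgroups normalized by a lattice}

\begin{lem}\label{lem:key}
Assume $(\mathrm F_i)$, and let $G'=\prod_{j\ne i}G_j$. Let $N\le G$ be closed and normalized by $\Gamma$. If $N\cap G_i$ and $N\cap G'$ are discrete, then $N$ is discrete.
\end{lem}

\begin{proof}
Let $\Lambda$ be given by $(\mathrm F_i)$ and put $W=\overline{p_i(\Lambda)}$. Choose a compact open subgroup $U'\le G'$ with $N\cap U'=\{1\}$, and a decreasing sequence $(W_k)$ of open normal subgroups of $W$ with trivial intersection. The groups $K_k=N\cap(W_k\times U')$ are compact and open in $N$. They decrease to $\{1\}$, so they eventually lie in any given identity neighbourhood.

For $\lambda\in\Lambda$ we have $\lambda K_k\lambda^{-1}\le N\cap(W_k\times G')$ for all $k$, and hence $\lambda K_k\lambda^{-1}\le K_k$ for large $k$. Since $\Lambda$ is finitely generated, it normalizes $K_k$ for large $k$. For such $k$, the compact group $p_i(K_k)$ is normalized by $W$.

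Suppose that $N$ is not discrete. Then $K_k\neq\{1\}$, and $p_i$ is injective on $K_k$ by the choice of $U'$. For large $k$ the group $p_i(K_k)$ fixes a vertex of $X_i$. So one of its elements fixes some vertex and moves a neighbour of it. Fix a finite set $Z$ of representatives of the $G_i$-orbits in $VX_i$. Let $J\subset G_i$ be the compact set of elements that fix a vertex of $Z$ and move a neighbour of that vertex. Then there is $g_k\in G_i$ such that $g_k\,p_i(K_k)\,g_k^{-1}$ meets $J$.

The images in $G/\Gamma$ of the sets $g_k(W\times U')$ all have the same positive measure. By $(*)$ there are a compact set $\Omega$ and elements $u_k\in W\times U'$, $\omega_k\in\Omega$, $\gamma_k\in\Gamma$ with $g_ku_k=\omega_k\gamma_k$. Consider
\[
L_k=(g_ku_k)K_k(g_ku_k)^{-1}\le\omega_kN\omega_k^{-1}.
\]
Since $W$ normalizes $p_i(K_k)$, the group $p_i(L_k)=g_k\,p_i(K_k)\,g_k^{-1}$ meets $J$. The projection of $L_k$ to $G'$ is a $U'$-conjugate of that of $K_k$, so it shrinks to the identity.

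Choose $l_k\in L_k$ with $p_i(l_k)\in J$. After extraction, $l_k\to l\in J$ and $\omega_k\to\omega$. Then $\omega^{-1}l\omega$ is a non-trivial element of $N\cap G_i$ that fixes a vertex of $X_i$. But $N\cap G_i$ is a discrete normal subgroup of $G_i$, so it acts freely. This is a contradiction.
\end{proof}

The next statement plays the role that \cite[Proposition~4.6]{CLB} plays for cocompact lattices and Kazhdan groups.

\begin{prop}\label{prop:normalized}
Assume $(\mathrm F_i)$ for all $i$ with at most one exception. Let $N\le G$ be closed and normalized by $\Gamma$, and let $\Sigma$ be the set of $j$ such that $N\cap G_j$ is discrete. Then $p_\Sigma(N)$ is discrete.
\end{prop}

\begin{proof}
Let $\Pi$ be the complement of $\Sigma$, and let $N_0=\prod_{j\in\Pi}(N\cap G_j)$. The group $P=G_\Pi/N_0$ is compact and $N/N_0$ is closed in $P\times G_\Sigma$. Hence $N'=p_\Sigma(N)$ is closed. It is normalized by $\Gamma$.

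We claim that $N'\cap G_j$ is discrete for each $j\in\Sigma$. This group is the projection to $G_j$ of $M=(N/N_0)\cap(P\times G_j)$. If it is not discrete, it is cocompact in $G_j$, and so $M$ is cocompact in $P\times G_j$. As $M\cap G_j=N\cap G_j$ is discrete, $M\cap P$ is open in $M$ by Proposition~\ref{prop:quoted}(ii). The closed subgroup $N'\cap G_j$ is then countable, hence discrete. This proves the claim.

Suppose that $N'$ is not discrete, and let $\Theta\subseteq\Sigma$ be minimal such that $N'\cap G_\Theta$ is not discrete. By the claim $|\Theta|\ge2$, so $(\mathrm F_i)$ holds for some $i\in\Theta$. By minimality, Lemma~\ref{lem:key} applies to $N'\cap G_\Theta$ and shows that it is discrete, a contradiction.
\end{proof}

\subsection{The set of discrete overgroups}

\begin{prop}\label{prop:closed}
Assume $(\mathrm F_i)$ for all $i$ with at most one exception. If discrete overgroups $\Gamma_k$ of $\Gamma$ converge to $H\in\sub(G)$, then $H$ is discrete.
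\end{prop}

\begin{proof}
We have $\Gamma\le H$, and $\Gamma$ has finite index in each $\Gamma_k$. Let $\Sigma$ be the set of $j$ such that $H\cap G_j$ is discrete, and let $\Pi$ be its complement. By Proposition~\ref{prop:normalized} the group $p_\Sigma(H)$ is discrete, so it suffices to show that $\Pi$ is empty. Suppose it is not.

Choose a compact open subgroup $U_\Sigma\le G_\Sigma$ meeting $p_\Sigma(H)$ trivially, and let $O=G_\Pi\times U_\Sigma$. The group $H\cap O$ contains $\prod_{j\in\Pi}G_j^{(\infty)}$, so it has finitely many orbits on $\prod_{j\in\Pi}VX_j$. Since $O$ is open, $\Gamma_k\cap O$ converges to $H\cap O$. By Lemma~\ref{lem:orbits}, $\Gamma_k\cap O$ has finitely many orbits for large $k$. So does its finite index subgroup $\Gamma\cap O=\Gamma\cap G_\Pi$, which is thus a cocompact lattice in $G_\Pi$.

The group $p_\Pi(\Gamma)$ contains and normalizes this lattice. By Proposition~\ref{prop:quoted}(i) it is itself a cocompact lattice, and it has dense projections. Each $p_\Pi(\Gamma_k)$ contains it with finite index, hence is discrete. By Theorem~\ref{thm:CLB}(ii) the groups $p_\Pi(\Gamma_k)$ take finitely many values. Their union is then a closed discrete set, and it contains $p_\Pi(H)$. This is impossible, since $H\cap G_j$ is not discrete for $j\in\Pi$.
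\end{proof}

The remaining argument adapts those of \cite{BM3}, \cite[Theorem~9.3]{GL} and \cite[Proposition~5.8]{CLB} so that $\Gamma$ need not be finitely generated.

\begin{proof}[Proof of Theorem~\ref{thm:wang}]
We begin with an observation. Suppose that $\Lambda\le G$ has finitely many orbits on each $VX_i$. Let $V_\Lambda$ be the compact open subgroup of $G$ that fixes a chosen set of orbit representatives in each $VX_i$. A subgroup of $V_\Lambda$ normalized by $\Lambda$ fixes all vertices, hence is trivial. In particular the centralizer of $\Lambda$ is discrete. By Lemma~\ref{lem:orbits}, $\Gamma$ has a finitely generated subgroup $\Lambda_0$ to which this applies.

Suppose that $\Gamma$ has infinitely many discrete overgroups. Then a sequence $(\Gamma_k)$ of pairwise distinct ones converges to some $H$, which is discrete by Proposition~\ref{prop:closed}. Choose a compact open subgroup $V\le V_{\Lambda_0}$ with $H\cap V=\{1\}$. The groups $\Gamma_k\cap V$ eventually lie in any identity neighbourhood. So for large $k$ they are normalized by the finitely many generators of $\Lambda_0$, and are therefore trivial. We discard the other terms. The covolume of $\Gamma_k$ is now at least the measure of $V$, so $[\Gamma_k:\Gamma]\le m$ for some constant $m$.

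For $h\in\Gamma_k$ we have $V\cap h\Gamma h^{-1}=\{1\}$, so the image of $Vh$ in $G/\Gamma$ has the same measure as $V$. By $(*)$ there is a compact set $\Omega$, independent of $k$ and $h$, with $h\in V\Omega\Gamma$. Thus
\begin{equation}\label{eq:cosets}
\Gamma_k=(\Gamma_k\cap V\Omega)\,\Gamma.
\end{equation}
Let $\Lambda$ be the intersection of all subgroups of index at most $m$ in $\Lambda_0$. It has finite index in $\Lambda_0$, so it is finitely generated and its centralizer is discrete. For $h\in\Gamma_k$, the group $\Lambda_0\cap h^{-1}\Gamma h$ has index at most $m$ in $\Lambda_0$. Hence $\Gamma_k\cap V\Omega$ is contained in
\[
\Phi=\{h\in V\Omega: h\Lambda h^{-1}\le\Gamma\}.
\]
As $\Gamma$ is discrete and $V\Omega$ is compact, each generator of $\Lambda$ has finitely many conjugates under elements of $\Phi$. So $\Phi$ lies in finitely many cosets of the centralizer of $\Lambda$. Being relatively compact, $\Phi$ is finite. By \eqref{eq:cosets} the sequence $(\Gamma_k)$ takes finitely many values, a contradiction.

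It remains to verify $(\mathrm F_i)$ in the three cases. For a compact open subgroup $W\le G_i$, the group $\Gamma_W=\Gamma\cap p_i^{-1}(W)$ is a lattice in $W\times\prod_{j\ne i}G_j$, and its image in $W$ is dense. In case (1) it is cocompact in a compactly generated group. In case (2) it has property (T) \cite[Theorem~1.7.1]{BHV}. In both cases $\Gamma_W$ is finitely generated, which gives $(\mathrm F_i)$. In case (3), take for $W$ a topologically finitely generated pro-$p$ group. Its Frattini subgroup is open \cite[Proposition~1.14]{DDMS}. So finitely many elements of $\Gamma_W$ map onto the Frattini quotient of $W$, and their images generate a dense subgroup of $W$.
\end{proof}

\end{document}
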